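\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\mathrm e}
\newcommand{\one}{\mathbf 1}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\dep}{dep}

\title{Deterministic Approximate Counting of Spin Systems up to the Spectral Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

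\begin{document}

\begin{abstract}
We give a deterministic fully polynomial-time approximation scheme (\textbf{FPTAS}) for bounded-degree Ising models whose interaction matrix has all its eigenvalues in an interval of length $1-\delta$, for any fixed $\delta>0$. The signs of the couplings and the external fields are arbitrary. The constant $1$ is optimal unless $\mathbf P=\mathbf{NP}$, and it was previously reached only by randomized algorithms. We also obtain an \textbf{FPTAS} for $q$-spin systems with positive interactions, under a spectral condition whose constant does not depend on $q$.

Uniform strong spatial mixing, bounded total influence and zero-freeness can all fail under these conditions. Our algorithm represents the events of a sampler of logarithmic depth by vectors in a Hilbert space. We prove that these vectors concentrate on an explicit subspace of polynomial dimension, and we recover marginal probabilities by a recursion on positive semidefinite matrices over that subspace.
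\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
A spin system turns pairwise interactions on a graph into a probability distribution on configurations. Its normalizing constant, the partition function, is usually $\#\mathbf P$-hard to evaluate. A long line of work asks when it can be approximated efficiently, and whether random bits are needed to do so.

We consider $q$-spin systems with positive interactions on a graph $G=(V,E)$ with $n$ vertices. A configuration $\sigma\in[q]^V$ has weight $\prod_{v}\lambda_v(\sigma_v)\prod_{uv\in E}M_{uv}(\sigma_u,\sigma_v)$. Let $s(\sigma)\in\{0,1\}^{V\times[q]}$ be the indicator vector of the pairs $(v,\sigma_v)$. After taking logarithms, the partition function and the Gibbs distribution become
\begin{equation}\label{eq:model}
 Z(H,h)=\sum_{\sigma\in[q]^V}\exp\Bigl(\tfrac12 s(\sigma)^\top Hs(\sigma)+h^\top s(\sigma)\Bigr),
 \qquad
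 \mu(\sigma)\propto\exp\Bigl(\tfrac12 s(\sigma)^\top Hs(\sigma)+h^\top s(\sigma)\Bigr).
\end{equation}
The symmetric matrix $H$ is \emph{supported on $G$}: its $q\times q$ block $H_{uv}$ vanishes whenever $u\ne v$ are not adjacent. For instance, $H_{uv}$ may be the entrywise logarithm of $M_{uv}$ with its row and column means removed, the rest being absorbed in $h$. For two spins we use the customary Ising form
\[
 Z_{\mathrm{Ising}}(J,h)=\sum_{\sigma\in\{\pm1\}^V}\exp\bigl(\tfrac12\sigma^\top J\sigma+h^\top\sigma\bigr).
\]

The main deterministic methods at high temperature are correlation decay \cite{Wei06}, polynomial interpolation \cite{Bar16,PR17}, derandomized local samplers \cite{FGWWY25} and linear programs built from couplings \cite{CFGZZ25}. Li and Yang \cite{LY26}, extending \cite{SSSY17}, give an \textbf{FPTAS} for positive multi-spin systems when the connective constant times the Birkhoff contraction coefficient is below $1$. Yin and Zhang \cite{YZ26} remove the degree from the exponent of the running time for several models in their uniqueness regimes. These results rest on adding up the absolute values of influences, or on a zero-free region, and the two hypotheses are closely related \cite{SS26}. For Ising couplings $\pm\beta$ and arbitrary fields on a $\Delta$-regular graph, they reach $\beta\approx1/\Delta$, whatever the signs are.

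Randomized algorithms can exploit cancellations between the signs. Write
\[
 \sd(J)=\lambda_{\max}(J)-\lambda_{\min}(J)
\]
for the \emph{spectral diameter} of a symmetric matrix. Building on Bauerschmidt and Bodineau \cite{BB19}, Eldan, Koehler and Zeitouni \cite{EKZ22} proved that the Glauber dynamics mixes rapidly whenever $\sd(J)<1$; see also \cite{AJKPV22}. This gives a randomized approximation scheme, and it allows $\beta$ of order $1/\sqrt\Delta$. Galanis, Kalavasis and Kandiros \cite{GKK24} showed that approximation is $\mathbf{NP}$-hard above this threshold.

The deterministic results we know of that use such cancellations need a random instance or very small couplings. They concern random regular graphs \cite{CWZ26}, the Sherrington--Kirkpatrick model (see \cite[Section~1.2]{YZ26}), and zero-field models with couplings of size $O(1/n)$ \cite{Yi26}.

In this work we reach the spectral threshold deterministically, in polynomial time, on every graph of bounded degree. Li and Yang \cite[Section~1.3]{LY26} raise the question of how far deterministic counting can follow randomized counting. Our result shows that it can follow into a regime where influences are not summable and complex zeros approach the real axis.

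\subsection{Main results}

\subsubsection*{Computation model}
Algorithms run on a deterministic Turing machine. An instance $\Phi$ consists of a rational interaction matrix and a rational field, and $|\Phi|$ is its length in bits. We compute $\ln Z$ to additive error $\varepsilon$. If an instance is given by rational weights $\lambda_v,M_{uv}$, we round their logarithms to $O(\log(n/\varepsilon))$ binary places and exponentiate the answer, which gives an \textbf{FPTAS} in the usual sense.

\begin{theorem}[Ising model]\label{thm:ising}
Fix an integer $\Delta\ge1$ and $\delta\in(0,1)$. There is a deterministic algorithm with the following guarantee. Given a symmetric matrix $J$ supported on a graph of maximum degree at most $\Delta$ with $\sd(J)\le1-\delta$, any field $h$, and $\varepsilon\in(0,1)$, it computes $\ln Z_{\mathrm{Ising}}(J,h)$ to additive error $\varepsilon$ in $(|\Phi|/\varepsilon)^{C}$ bit operations, where $C$ depends only on $\Delta$ and $\delta$.
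\end{theorem}

The hardness result of \cite{GKK24} has a bounded-degree version whose threshold tends to $1$ as the degree grows. Hence no constant larger than $1$ works for all $\Delta$, unless $\mathbf P=\mathbf{NP}$.

Theorem~\ref{thm:ising} is the case $q=2$ of the next theorem. Put
\[
 \Lambda_2=2,\qquad \Lambda_q=4/\sqrt5>1.78\quad\text{for }q\ge3 .
\]

\begin{theorem}[Multi-spin systems]\label{thm:multi}
Fix integers $q\ge2$, $\Delta\ge1$ and $\delta\in(0,1)$. There is a deterministic algorithm with the following guarantee. Given $H$ supported on a graph of maximum degree at most $\Delta$ with $\sd(H)\le\Lambda_q-\delta$, any field $h$, and $\varepsilon\in(0,1)$, it computes $\ln Z(H,h)$ to additive error $\varepsilon$ in $(|\Phi|/\varepsilon)^{C}$ bit operations, where $C$ depends only on $q,\Delta$ and $\delta$.
\end{theorem}

With high probability, a uniformly random signing of a random $\Delta$-regular graph has spectral radius at most $2\sqrt{\Delta-1}+o(1)$ \cite{MOP20}. Theorem~\ref{thm:ising} therefore has the following consequence.

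\begin{corollary}[Diluted spin glasses]\label{cor:glass}
Fix $\Delta\ge3$ and a rational $0<\beta<1/(4\sqrt{\Delta-1})$. With high probability over a random $\Delta$-regular graph with independent uniform couplings $\pm\beta$, the algorithm of Theorem~\ref{thm:ising} is an \textup{\textbf{FPTAS}} for all external fields, including fields chosen after the couplings.
\end{corollary}

For comparison, the connective-constant condition on these graphs is $(\Delta-1)\tanh\beta<1$.

\begin{remark}[The usual hypotheses fail]\label{rem:fail}
Take the complete $d$-ary tree of height $k$ with all couplings equal to $\beta=c/\sqrt d$. Then $\sd(J)\le4c$. However small $c>0$ is, $d\tanh\beta>1$ for large $d$, so uniform strong spatial mixing fails. At zero field the covariances between the root and the leaves sum to $(d\tanh\beta)^k=n^{\Omega(1)}$, so the total influence is unbounded.

There is no zero-free neighborhood of fixed size either. Give the leaves a field $z$ and the root a field $u$, and write $Z=\e^uZ_+(z)+\e^{-u}Z_-(z)$. If $Z\ne0$ for all complex $|u|,|z|<c_0$, then $Z_+/Z_-$ omits a fixed neighborhood of $-1$. So $Z_-/(Z_++Z_-)$ is analytic and bounded on $|z|<c_0$, uniformly in $k$. But its derivative at $0$ is $-\frac12(d\tanh\beta)^k$.
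\end{remark}

\subsection{Technical overview}

\subsubsection*{Events as vectors}
We run a local sampler for $T=O(\log(n/\varepsilon))$ rounds and compute the law of one output spin. If spins are drawn by comparing uniform variables with thresholds, a change of size $\beta$ in a local field flips a spin with probability of order $\beta$. Such flips do not cancel. We instead encode each random choice by the unit vector of the square roots of its probabilities. A change in the field then rotates this vector linearly, and contributions of opposite signs cancel. Every event $E$ becomes a vector $\psi_E$ in a tensor product with one factor for each random choice.

This encoding is standard in quantum state preparation \cite{GR02,LYC14}. For binary choices it is the chaos expansion in normalized martingale differences \cite{Pri08}. Our algorithm is classical.

\subsubsection*{Localization}
As in the study of noise sensitivity \cite{BKS99}, the squared coefficients of $\psi_E$ define a measure on sets of random choices. We show that, up to mass $\e^{O(T)-\Omega(k)}$, these sets lie in connected sets of size $k$ around the output. Two local inequalities move the dependence on an early choice to later choices. We sum them using an operator norm, with exponential weights in the manner of Combes and Thomas \cite{CT73}. A differential inequality for a generating function then gives the exponential tail.

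\subsubsection*{A recursion on matrices}
Taking $k=O(T)$ gives a subspace of polynomial dimension. On it we represent multiplication by the indicator of each spin value by a matrix, computed from the matrices of the parent spins. All these matrices are positive semidefinite contractions. As a result, the error depends only on how much the \emph{true} vectors $\psi_E$ leak out of the subspace. It grows by a constant factor per round, which a larger $k=O(T)$ absorbs. Truncated operator expansions have been used to simulate noisy random quantum circuits \cite{AGLLV23}, where the error is bounded on average over the circuit. Our bound holds for every instance.

\subsubsection*{A contracting sampler}
The local inequalities require spins to communicate only through very noisy Gaussian channels. We start from the Hubbard--Stratonovich decomposition, as in \cite{BB19}. We replace the square root of the interaction matrix by a polynomial, so that the sampler is local, and correct the difference exactly by a noisy heat-bath sweep. We also split the Gaussian field into many copies and refresh one copy per round. This last step is what gives the sharp constant.

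\subsection{Discussion}

\subsubsection*{Unbounded degree}
The randomized result of \cite{EKZ22} needs no degree bound, and ours does. Our exponent $C$ is also very large. We do not know whether the compression method of \cite{YZ26} can remove its dependence on $\Delta$.

\subsubsection*{Spectral independence}
The spectral condition is a basic source of spectral independence \cite{ALO20} without bounded total influence. It is natural to ask whether spectral independence under all pinnings always yields an \textbf{FPTAS} on bounded-degree graphs. We do not prove this. Our argument needs a sampler that contracts from every starting state, and it does not cover hard constraints such as proper colorings.

\subsubsection*{More than two spins}
The gap between $\Lambda_q$ and $2$ for $q\ge3$ comes only from Lemma~\ref{lem:gate}. We do not know whether Theorem~\ref{thm:multi} holds with the constant $2$ for all $q$.

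\subsection{Organization}
Section~\ref{sec:prelim} states the two local inequalities and defines channel networks, the class of samplers we work with. Section~\ref{sec:local} proves localization, and Section~\ref{sec:alg} gives the algorithm for channel networks. Section~\ref{sec:spin} constructs the sampler and proves Theorems~\ref{thm:ising} and~\ref{thm:multi}. The local inequalities are proved in Appendix~\ref{app:contraction}, and the parameters of the sampler are chosen in Appendix~\ref{app:parameters}.

\subsection{AI disclosure}
This paper, including its proofs, was produced by an AI system.

\section{Preliminaries}\label{sec:prelim}

\subsection{Mathematical notations}
Hilbert spaces are real. For a matrix, $\|\cdot\|$ is the operator norm. For a tuple of vectors, such as a gradient, $\|\cdot\|^2$ is the sum of the squared norms. A scalar matrix acts on tuples of vectors with the same operator norm as on tuples of numbers.

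Let $e_1,\dots,e_q$ be the standard basis of $\R^q$, and put $e_0=0$. The standard basis of $\R^{q+1}$ is written $\ket0,\dots,\ket q$, and $\proj a$ is the projection onto $\ket a$. For $y\in\R^q$, let $\pi(y)$ be the distribution on $[q]$ with $\pi_a(y)\propto\e^{y_a}$. Since
\begin{equation}\label{eq:softmax}
 \frac{\partial\sqrt{\pi_a}}{\partial y_b}=\tfrac12\sqrt{\pi_a}\,(\one_{a=b}-\pi_b),
\end{equation}
every polynomial in $\sqrt{\pi_1},\dots,\sqrt{\pi_q}$ has bounded derivatives of each order. For a distribution $p$ on $[q]$ and vectors $f=(f_1,\dots,f_q)$, let
\[
 \Var_p(f)=\sum_ap_a\|f_a\|^2-\Bigl\|\sum_ap_af_a\Bigr\|^2=\sum_{a<b}p_ap_b\|f_a-f_b\|^2 .
\]

\subsection{Hermite expansion}
The normalized Hermite polynomials $\mathrm{He}_0=1,\mathrm{He}_1,\dots$ are an orthonormal basis for the standard Gaussian measure, and $\mathrm{He}_l'=\sqrt l\,\mathrm{He}_{l-1}$. Let $f=\sum_{\mathbf l}\widehat f(\mathbf l)\prod_y\mathrm{He}_{l_y}(g_y)$ be a smooth vector-valued function of independent standard Gaussians $g_y$, with bounded derivatives. Differentiating once in each coordinate of a set $Y$ gives
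\begin{equation}\label{eq:hermite}
 \E\|\partial_Yf\|^2=\sum_{\mathbf l}\|\widehat f(\mathbf l)\|^2\prod_{y\in Y}l_y .
\end{equation}
In particular, the Gaussian Poincar\'e inequality $\E\|f-\E f\|^2\le\E\|\nabla f\|^2$ holds.

\subsection{Two contraction inequalities}
Both lemmas below are proved in Appendix~\ref{app:contraction}. The first bounds the dependence on a local field by the dependence on the spin drawn from it.

\begin{lemma}\label{lem:gate}
There are orthogonal matrices $R(y)$ on $\R^{q+1}$, for $y\in\R^q$, whose entries are fixed polynomials in the $\sqrt{\pi_a(y)}$ and which satisfy $R(y)\ket0=\sum_{a\in[q]}\sqrt{\pi_a(y)}\ket a$, with the following property. For all vectors $f_1,\dots,f_q$ in a Hilbert space, the vector
\[
 \Theta(y;f)=\sum_{a\in[q]}\sqrt{\pi_a(y)}\;R(y)^\top\ket a\otimes f_a
\]
satisfies $\|\nabla_y\Theta(y;f)\|^2\le2\Lambda_q^{-2}\Var_{\pi(y)}(f)$.
\end{lemma}

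The $\ket0$-component of $\Theta(y;f)$ is $\sum_a\pi_a(y)f_a$. Hence
\begin{equation}\label{eq:theta}
 \|\Theta(y;f)\|^2=\sum_a\pi_a(y)\|f_a\|^2,\qquad
 \|(I-\proj0)\Theta(y;f)\|^2=\Var_{\pi(y)}(f).
\end{equation}

The second lemma bounds the dependence on a spin by the dependence on the Gaussian variables that the spin shifts.

\begin{lemma}\label{lem:channel}
Let $g$ be a standard Gaussian vector in $\R^d$, and let $A\in\R^{d\times q}$ satisfy $\|A\|\le\alpha$. Let $f$ be a smooth function from $\R^d$ to a Hilbert space, with bounded gradient. For every positive distribution $p$ on $[q]$,
\[
 \E\Var_p\bigl((f(g+Ae_a))_{a\in[q]}\bigr)\le\tfrac12\e^{\alpha^2/4}\sum_ap_a\,\E\|A^\top\nabla f(g+Ae_a)\|^2 .
\]
\end{lemma}

\subsection{Channel networks}
\begin{definition}[Channel network]\label{def:network}
A \emph{channel network} is a finite directed acyclic graph whose vertices, called \emph{cells}, are divided into \emph{spins} and \emph{channels}. Every arc joins a spin and a channel. An arc $i\to w$ into a channel carries a matrix $A_{wi}\in\R^{q\times q}$, and an arc $w\to j$ into a spin carries a matrix $C_{jw}\in\R^{q\times q}$. Each spin $j$ has a field $h_j\in\R^q$, and each cell has a \emph{time} in $\{1,\dots,T\}$.

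Given independent standard Gaussian vectors $g_w\in\R^q$, the network generates in topological order
\[
 z_w=g_w+\sum_{i\to w}A_{wi}e_{X_i},\qquad X_j\sim\pi\Bigl(h_j+\sum_{w\to j}C_{jw}z_w\Bigr).
\]
\end{definition}

We regard $A$ and $C$ as block matrices and put $W=CA$. The \emph{parents} of a spin $j$ are the spins $i$ with a path $i\to w\to j$. The \emph{ancestors} of $j$ are all cells, of either kind, with a nontrivial directed path to $j$. Distances and connectivity refer to the underlying undirected graph.

\begin{definition}\label{def:contracting}
Let $D\ge2$ be an integer and let $\kappa<1$. A channel network is \emph{$D$-local} if
\begin{itemize}
 \item every cell has degree at most $D$, and every arc matrix has norm at most $D$;
 \item along each arc the time increases by an amount in $\{0,\dots,D\}$;
 \item a directed path contains at most $D$ cells of any one time.
\end{itemize}
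It is \emph{$\kappa$-contracting} if there are $\alpha\le1$ and $\beta_0,\dots,\beta_{2D}\ge0$ such that
\begin{itemize}
 \item the block column $A_{\cdot i}$ has norm at most $\alpha$ for every spin $i$;
 \item for all $t$ and $s$, the submatrix $W^{t+s,t}$ with rows of time $t+s$ and columns of time $t$ has norm at most $\beta_s$;
 \item $\e^{\alpha^2/4}\Lambda_q^{-2}\bigl(\sum_s\beta_s\bigr)^2\le\kappa$.
\end{itemize}
\end{definition}

Neither property involves the fields. Both are preserved when we keep only one spin and its ancestors. This restriction does not change the law of that spin, and it makes the network connected.

\section{Localization in Channel Networks}\label{sec:local}
Throughout this section the network is connected, $D$-local and $\kappa$-contracting.

\subsection{Events as vectors}
Give each spin a \emph{register} $\R^{q+1}$. The tensor product $\mathcal K$ of the registers has a basis $\ket x$, where $x$ assigns a label in $\{0,\dots,q\}$ to each spin. Let $\eta=(\eta_j)$ be a family of vectors in $\R^q$. The \emph{gate} $O_j(\eta)$ is the orthogonal map that acts on $\ket x$ by applying
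\[
 R\Bigl(\eta_j+\sum_iW_{ji}e_{x_i}\Bigr)
\]
to register $j$. Let $O(\eta)$ be the product of all gates, with parents acting first. Two gates commute if neither spin is a parent of the other, so every topological order gives the same product. By induction along the order,
\[
 O(\eta)\ket{0\cdots0}=\sum_x\sqrt{P_\eta(x)}\,\ket x,
 \qquad P_\eta(x)=\prod_j\pi_{x_j}\Bigl(\eta_j+\sum_iW_{ji}e_{x_i}\Bigr),
\]
where $x$ ranges over labelings by $[q]$. Note that $P_{h+Cg}$ is the law of $X$ given $g$.

By an \emph{event} we mean a conjunction of conditions $X_i=a$ with $a\in[q]$. Let $\one_E$ be the projection onto the span of the $\ket x$ that satisfy $E$. Define
\[
 \Psi_E(\eta)=O(\eta)^\top\one_EO(\eta)\ket{0\cdots0},\qquad\psi_E(g)=\Psi_E(h+Cg).
\]
We view $\psi_E$ as an element of the Gaussian $L^2$ space $\mathcal H$ of $\mathcal K$-valued functions of $g$. The empty conjunction gives the constant function $\psi_\varnothing=\ket{0\cdots0}$. Moreover,
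\begin{equation}\label{eq:psi}
 \|\psi_E\|^2=\langle\psi_\varnothing,\psi_E\rangle=\Pr[E],\qquad
 \psi_E=\sum_{a\in[q]}\psi_{E\wedge(X_i=a)} .
\end{equation}

Let $j$ be a spin, let $a\in[q]$, and let $x$ be an assignment of the parents of $j$. Let $Q_j^{a,x}$ be the projection on $\mathcal H$ that acts at the point $g$, on register $j$, as
\[
 R(y)^\top\proj aR(y),\qquad y=h_j+(Cg)_j+\sum_iW_{ji}e_{x_i}.
\]

\begin{fact}\label{fact:local}
If $E$ contains the conditions that the parents of $j$ equal $x$, then $Q_j^{a,x}\psi_E=\psi_{E\wedge(X_j=a)}$.
\end{fact}
\begin{proof}
Let $\one_x$ be the projection for the parent conditions. The gates after $O_j$ commute with $\one_x$ and with $\proj a$ on register $j$. The gate $O_j$ commutes with $\one_x$, and the gates before it do not involve register $j$. Hence $O^\top\proj a\one_xO=Q_j^{a,x}\,O^\top\one_xO$. Apply both sides to $\psi_E$.
\end{proof}

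The products of a Hermite monomial and a vector $\ket x$ form an orthonormal basis of $\mathcal H$. The \emph{support} of a basis vector consists of the spins with a nonzero label and the channels with a nonzero Hermite index. Let $N_c$ be the projection onto the basis vectors whose support contains the cell $c$. Thus $N_i=I-\proj0$ on register $i$ for a spin, and $N_w=I-\E_{g_w}$ for a channel. For a set $U$ of cells put $N_U=\prod_{c\in U}N_c$.

Fix an event $E$ and drop it from the notation. Let $\nu(\Sigma)$ be the sum of the squared coefficients of $\psi$ over the basis vectors with support exactly $\Sigma$, and put
\[
 \Inf(U)=\|N_U\psi\|^2=\sum_{\Sigma\supseteq U}\nu(\Sigma).
\]
We write $U+c$ for $U\cup\{c\}$.

\subsection{A recursion for influences}
Say that $U$ \emph{avoids} a spin $j$ if it contains neither $j$ nor any ancestor of $j$.

\begin{lemma}\label{lem:step}
Fix a set $U$ of cells, and define $k_j=N_U\bigl[(\nabla_{\eta_j}\Psi)(h+Cg)\bigr]\in\mathcal H^q$ for every spin $j$.
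\begin{enumerate}
 \item[(a)] If $U$ avoids $j$, then $\|k_j\|^2\le2\Lambda_q^{-2}\Inf(U+j)\le\Inf(U+j)$.
 \item[(b)] If $w\notin U$ is a channel, then $\Inf(U+w)\le\bigl\|\sum_jC_{jw}^\top k_j\bigr\|^2$.
 \item[(c)] Suppose that $U$ avoids the spin $i$, that $U$ contains no out-neighbor of $i$, and that $E$ does not mention $i$. Then $\Inf(U+i)\le\frac12\e^{\alpha^2/4}\bigl\|\sum_jW_{ji}^\top k_j\bigr\|^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a spin $j$, and let $\mathcal A$ be the set of spins among its ancestors. Write $O=O'O_jO_{\mathcal A}$, where $O_{\mathcal A}$ is the product of the gates of $\mathcal A$ and $O'$ is the product of the remaining gates other than $O_j$. The operator $O'^\top\one_EO'$ preserves the labels of $\mathcal A+j$. So it maps $\ket{x,a}\otimes\ket{0\cdots0}$ to $\ket{x,a}\otimes f_{x,a}$, where $x$ labels $\mathcal A$, $a$ labels $j$, and $f_{x,a}$ is a vector in the other registers. The vector $f_{x,a}$ does not depend on $\eta_j$. Therefore
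\begin{equation}\label{eq:split}
 \Psi=O_{\mathcal A}^\top\sum_{x\in[q]^{\mathcal A}}\sqrt{P(x)}\,\ket x\otimes\Theta(y_x;f_{x,\cdot}),
 \qquad y_x=\eta_j+\sum_iW_{ji}e_{x_i},
\end{equation}
where $P$ is the marginal of $P_\eta$ on $\mathcal A$. The gradient $\nabla_{\eta_j}\Psi$ is given by the same formula with $\nabla_y\Theta$ in place of $\Theta$.

Now set $\eta=h+Cg$. Then $O_{\mathcal A}$, $P(x)$ and $y_x$ depend only on the $g_w$ with $w$ an ancestor of $j$. If $U$ avoids $j$, applying $N_U$ to either formula therefore just replaces $f_{x,a}$ by $N_Uf_{x,a}$. Since $N_j$ commutes with the orthogonal map $O_{\mathcal A}$, \eqref{eq:theta} gives
\begin{equation}\label{eq:variance}
 \Inf(U+j)=\E\sum_xP(x)\Var_{\pi(y_x)}(N_Uf_{x,\cdot}).
\end{equation}
In the same way $\|k_j\|^2=\E\sum_xP(x)\|\nabla_y\Theta(y_x;N_Uf_{x,\cdot})\|^2$. Lemma~\ref{lem:gate} proves (a).

For a channel $w\notin U$, the chain rule gives
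\begin{equation}\label{eq:chain}
 \nabla_{g_w}N_U\psi=\sum_jC_{jw}^\top k_j .
\end{equation}
The Poincar\'e inequality in $g_w$ proves (b).

For (c), use \eqref{eq:split} and \eqref{eq:variance} with $j=i$. As $E$ does not mention $i$, the label $a$ enters $f_{x,a}$ only by adding $W_{li}e_a=(CA_{\cdot i}e_a)_l$ to the argument of each later gate $O_l$. Hence $f_{x,a}(g)=f_{x,0}(g+A_{\cdot i}e_a)$. This shift moves only the out-neighbors of $i$. They are not in $U$, so
\[
 (N_Uf_{x,a})(g)=(N_Uf_{x,0})(g+A_{\cdot i}e_a).
\]
They are not ancestors of $i$ either, so $O_{\mathcal A}$, $P(x)$ and $y_x$ do not depend on their noise. Condition on the noise of all other channels, and apply Lemma~\ref{lem:channel} to each term of \eqref{eq:variance}. By \eqref{eq:split} and the first identity in \eqref{eq:theta}, the resulting bound is
\[
 \Inf(U+i)\le\tfrac12\e^{\alpha^2/4}\Bigl\|\sum_{w:\,i\to w}A_{wi}^\top\nabla_{g_w}N_U\psi\Bigr\|^2 .
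\]
Substituting \eqref{eq:chain} proves (c).
\end{proof}

\subsection{Exponential tails}
Let $S$ be a nonempty connected set of cells that contains every spin mentioned by $E$. Let $\tau(U)$ be the least size of a connected set of cells containing $U\cup S$. Then $\tau$ is increasing, and
\begin{equation}\label{eq:tau}
 \tau(U\cup U')\le\tau(U)+\tau(U'),\qquad|\tau(U+c)-\tau(U+c')|\le\operatorname{dist}(c,c').
\end{equation}

\begin{proposition}[Localization]\label{prop:tail}
There are $\theta_0>0$ and $K_0$, depending only on $D$ and $\kappa$, such that
\[
 \sum_\Sigma\nu(\Sigma)\,\e^{\theta_0\tau(\Sigma)}\le\e^{K_0|S|}.
\]
\end{proposition}
\begin{proof}
Let $\theta,\omega,\bar u\in(0,1)$ be small constants, chosen below. Put $\varphi(U)=\e^{\theta\tau(U)}\Inf(U)$. Let $\omega_c=1$ for a spin and $\omega_c=\omega$ for a channel, and let $t(c)$ be the time of $c$. Consider the polynomial
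\[
 F(u_1,\dots,u_T)=\sum_U\varphi(U)\,u^U,\qquad u^U=\prod_{c\in U}\omega_cu_{t(c)} .
\]
Its partial derivatives are
\begin{equation}\label{eq:partial}
 \partial_tF=\sum_Uu^U\sum_{c\notin U,\ t(c)=t}\omega_c\,\varphi(U+c).
\end{equation}
We set $\partial_tF=0$ for $t>T$. We will eliminate the variables in order of time. So fix $t$, and assume that $u_1=\dots=u_{t-1}=0$ and that the other variables lie in $[0,\bar u]$. Only sets $U$ whose cells all have time at least $t$ contribute to \eqref{eq:partial}. Fix such a set.

Call a cell of time $t$ \emph{far} if its distance from $U\cup S$ exceeds $R_0=D(2D+1)+2$, and \emph{near} otherwise. Let $c$ be far, and let $j$ be a spin reached from $c$ by at most two arcs. We claim that $U$ avoids $j$. Indeed, $j$ has time at most $t+2D$. A directed path from a cell of $U$ to $j$ would therefore have at most $D(2D+1)$ cells, and $c$ would be near.

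\emph{Far spins.} Put $\widehat k_j=\e^{\theta\tau(U+j)/2}k_j$ if $j$ has a far parent, and $\widehat k_j=0$ otherwise. Put
\[
 \widehat W_{ji}=\e^{\theta(\tau(U+i)-\tau(U+j))/2}\,W_{ji}.
\]
By \eqref{eq:tau}, $\|\widehat W_{ji}-W_{ji}\|\le(\e^\theta-1)\|W_{ji}\|$. The norms of the blocks in any row or column of $W$ sum to at most $D^4$. The Schur test gives
\[
 \|\widehat W^{t+s,t}\|\le\widehat\beta_s:=\beta_s+(\e^\theta-1)D^4\qquad(0\le s\le2D).
\]
Write $\widehat\beta=\sum_s\widehat\beta_s$, and let $\widehat k^{\,t+s}$ be the tuple of the $\widehat k_j$ of time $t+s$. Lemma~\ref{lem:step}(c), the Cauchy--Schwarz inequality and Lemma~\ref{lem:step}(a) give
\begin{equation}\label{eq:far-spins}
 \sum_{\text{far spins }i}\varphi(U+i)
 \le\tfrac12\e^{\alpha^2/4}\Bigl(\sum_s\widehat\beta_s\|\widehat k^{\,t+s}\|\Bigr)^2
 \le\sum_{s=0}^{2D}\kappa_s\sum_{\substack{\text{spins }j\notin U\\t(j)=t+s}}\varphi(U+j),
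\end{equation}
where $\kappa_s=\e^{\alpha^2/4}\Lambda_q^{-2}\widehat\beta\widehat\beta_s$. Since $\e^{\alpha^2/8}\le\Lambda_q$, we have $\sum_s\kappa_s\le\bigl(\sqrt\kappa+(2D+1)D^4(\e^\theta-1)\bigr)^2$. Choose $\theta$ so that this is at most $(1+2\kappa)/3$.

\emph{Far channels.} By Lemma~\ref{lem:step}(a) and (b), a far channel satisfies $\Inf(U+w)\le D^3\sum_{j:\,w\to j}\Inf(U+j)$. Hence
\begin{equation}\label{eq:far-channels}
 \sum_{\text{far channels }w}\varphi(U+w)\le\e D^4\sum_{s=0}^D\sum_{\substack{\text{spins }j\notin U\\t(j)=t+s}}\varphi(U+j).
\end{equation}

\emph{Near cells.} Put $L=DR_0$ and $K=\e^{R_0}D^{R_0+1}$. Let $n_t$ be the number of cells of $S$ with time in $[t-L,t+L]$. A near cell $c$ satisfies $\varphi(U+c)\le\e^{R_0}\varphi(U)$. It lies within distance $R_0$ of a cell of $U\cup S$, whose time then differs from $t$ by at most $L$. Hence
\begin{equation}\label{eq:near}
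 \sum_{\text{near }c}\varphi(U+c)\le K\bigl(n_t+|\{c\in U:t(c)\le t+L\}|\bigr)\varphi(U).
\end{equation}

Insert \eqref{eq:far-spins}--\eqref{eq:near} into \eqref{eq:partial}, and put $\kappa_s=0$ for $s>2D$. This gives
\[
 \partial_tF\le\sum_{s=0}^L(\kappa_s+\omega\e D^4+K\bar u)\,\partial_{t+s}F+Kn_tF.
\]
Choose $\omega$ and $\bar u$ so that the coefficients in the sum add up to at most $\bar\kappa=(2+\kappa)/3<1$. Moving the term $s=0$ to the left, we obtain constants $b_s\ge0$, independent of $t$, with
\begin{equation}\label{eq:pde}
 \partial_tF\le\sum_{s=1}^Lb_s\,\partial_{t+s}F+\frac{Kn_t}{1-\bar\kappa}F,\qquad\sum_sb_s\le\bar\kappa .
\end{equation}

Start with all variables equal to $\rho=(1-\bar\kappa)\bar u$. For $t=1,\dots,T$ in turn, decrease $u_t$ to zero at unit speed while increasing each $u_{t+s}$ at speed $b_s$. By induction on $t$, no variable exceeds $\rho+\bar\kappa\bar u=\bar u$, so \eqref{eq:pde} holds throughout. During step $t$, the value of $F$ decreases by a factor of at most $\exp(Kn_t\bar u/(1-\bar\kappa))$. At the end $F(0)=\varphi(\varnothing)\le\e^{|S|}$. Since $\sum_tn_t\le(2L+1)|S|$, we conclude that
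\[
 F(\rho,\dots,\rho)\le\e^{K_0|S|},\qquad K_0=1+\frac{(2L+1)K}{1-\bar\kappa}.
\]

Finally let $n_0=\lceil1/(\omega\rho)\rceil$ and $\theta_0=\theta/n_0$. Split a set $\Sigma$ into $U_1,\dots,U_{n_0}$ by placing each cell independently and uniformly. By \eqref{eq:tau}, $\tau(\Sigma)\le n_0\,\E\tau(U_1)$. Jensen's inequality gives
\[
 \e^{\theta_0\tau(\Sigma)}\le\E\,\e^{\theta\tau(U_1)}\le\sum_{U\subseteq\Sigma}(\omega\rho)^{|U|}\e^{\theta\tau(U)} .
\]
Multiplying by $\nu(\Sigma)$ and summing over $\Sigma$ gives at most $F(\rho,\dots,\rho)$.
\end{proof}

\begin{corollary}\label{cor:decay}
For all spins $i,j$, all $a\in[q]$ and all fields,
\[
 \bigl\|\nabla_{h_j}\Pr[X_i=a]\bigr\|^2\le\e^{K_0-\theta_0\operatorname{dist}(i,j)} .
\]
\end{corollary}
\begin{proof}
Take $E=(X_i=a)$, $S=\{i\}$ and $U=\varnothing$. By \eqref{eq:psi}, the entries of the gradient are the inner products of $\psi_\varnothing$ with the entries of $k_j$. Lemma~\ref{lem:step}(a) gives $\|k_j\|^2\le\Inf(\{j\})$. Every $\Sigma\ni j$ has $\tau(\Sigma)\ge\operatorname{dist}(i,j)$, so Proposition~\ref{prop:tail} applies.
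\end{proof}

\section{Approximate Marginals in Channel Networks}\label{sec:alg}
We allow the entries of a network to be real numbers that can be approximated to $b$ bits in time polynomial in $b$ and the input size.

\begin{theorem}\label{thm:network}
Fix $q$, $D$ and $\kappa<1$. Given a $D$-local, $\kappa$-contracting channel network with times in $\{1,\dots,T\}$, a spin $i_0$ and $\xi\in(0,1)$, a deterministic algorithm computes each $\Pr[X_{i_0}=a]$ to additive error $\xi$. Its running time is polynomial in $2^T$, $1/\xi$ and the input size.
\end{theorem}

We keep only $i_0$ and its ancestors, so that Section~\ref{sec:local} applies. Implicit constants in this section depend only on $q$, $D$ and $\kappa$. A \emph{cluster} is a connected set of cells containing $i_0$.

\subsection{The truncated space}
For a constant $K_1$, let $\mathcal H_k$ be the span of the basis vectors such that
\begin{itemize}
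 \item the support lies in a cluster of size at most $k$, and
 \item the product of the nonzero Hermite indices is at most $2^{K_1k}$.
\end{itemize}
Let $\Pi$ be the orthogonal projection onto $\mathcal H_k$. Note that $\psi_\varnothing\in\mathcal H_k$.

\begin{lemma}\label{lem:leak}
For a suitable integer $K_1$ and every $k\ge1$, the basis of $\mathcal H_k$ has $\e^{O(k)}$ elements and can be listed in $\e^{O(k)}$ steps. If the spins mentioned by $E$ lie in a cluster of size at most $\ell$, then
\[
 \|\psi_E-\Pi\psi_E\|\le\zeta:=\bigl(\e^{K_0\ell-\theta_0k}+\e^{-k}\bigr)^{1/2}.
\]
\end{lemma}
\begin{proof}
A cluster of size at most $k$ is the set of cells visited by a lazy walk of length $2k$ from $i_0$. So there are at most $(D+1)^{2k}$ such clusters. Each has at most $(q+1)^k$ labelings of its spins. It has at most $qk$ scalar Gaussian coordinates, so the number of admissible Hermite indices on it is at most $2^{2K_1k}(1+\sum_{l\ge1}l^{-2})^{qk}$. This proves the first assertion.

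By Proposition~\ref{prop:tail}, the basis vectors violating the first condition carry squared mass at most $\e^{K_0\ell-\theta_0k}$.

For the second condition, recall that $\psi_E=O^\top\one_EO\ket{0\cdots0}$. A scalar Gaussian coordinate occurs in at most $2D$ factors of this product, and each factor depends on at most $qD$ coordinates. The Leibniz rule and \eqref{eq:softmax} give $\|\partial_Y\psi_E\|\le\e^{O(|Y|)}$ for every set $Y$ of coordinates. Consider the basis vectors whose nonzero Hermite indices occupy exactly $Y$ and have product above $2^{K_1k}$. By \eqref{eq:hermite} they carry squared mass at most $\e^{O(|Y|)}2^{-K_1k}$. Under the first condition there are $\e^{O(k)}$ choices of $Y$, and $|Y|\le qk$. The total is at most $\e^{-k}$ when $K_1$ is large.
\end{proof}

\subsection{The matrix recursion}
\begin{definition}\label{def:matrices}
For each spin $j$ and each $a\in[q]$, define a matrix $P_j^a$ on $\mathcal H_k$, in topological order. If $j$ has parents $i_1,\dots,i_d$, set
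\begin{equation}\label{eq:recursion}
 P_j^a=\sum_{x\in[q]^d}Y_x^\top\,(\Pi Q_j^{a,x}\Pi)\,Y_x,\qquad Y_x=P_{i_d}^{x_d}\cdots P_{i_1}^{x_1}.
\end{equation}
When $d=0$, the sum has one term and $Y_x=I$.
\end{definition}

\begin{fact}\label{fact:psd}
Every $P_j^a$ is positive semidefinite, and $\sum_aP_j^a\preceq I$.
\end{fact}
\begin{proof}
Positivity is clear from \eqref{eq:recursion}. If the assertion holds for the parents, then $\sum_a(P_i^a)^2\preceq I$ for each parent $i$. Summing over $x_d,\dots,x_1$ in turn gives $\sum_xY_x^\top Y_x\preceq I$. It remains to use $\sum_aQ_j^{a,x}\preceq I$.
\end{proof}

Let $\dep(j)$ be the largest number of spins on a directed path ending at $j$, so that $1\le\dep(j)\le DT$. Put
\[
 \ell=1+2D^3T,\qquad K_2=q^{D^2}(2D^2+1),
\]
and let $\zeta$ be as in Lemma~\ref{lem:leak}.

\begin{proposition}\label{prop:error}
Suppose that $j$ and the spins mentioned by $E$ lie in a cluster of size at most $\ell-2D^2\dep(j)$. Then for every $a\in[q]$,
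\[
 \|P_j^a\Pi\psi_E-\Pi\psi_{E\wedge(X_j=a)}\|\le K_2^{\dep(j)}\zeta .
\]
\end{proposition}
\begin{proof}
We use induction on $\dep(j)$. Add the in-neighbors and the parents of $j$ to the cluster. The enlarged cluster has at most $\ell-2D^2(\dep(j)-1)$ cells. So Lemma~\ref{lem:leak} applies to every event on it, and the induction hypothesis applies to every such event together with any parent of $j$.

Fix $x$, and let $E_x$ be $E$ with the conditions that the parents equal $x$. The term of \eqref{eq:recursion} indexed by $x$ is a product of $2d+1$ matrices. We compare their successive actions with the following sequence of events.
\begin{itemize}
 \item The first $d$ matrices add the parent conditions one at a time, leading from $E$ to $E_x$. Each does so with error at most $K_2^{\dep(j)-1}\zeta$.
 \item The middle matrix adds the condition $X_j=a$. By Fact~\ref{fact:local} its error is $\|\Pi Q_j^{a,x}(\Pi\psi_{E_x}-\psi_{E_x})\|\le\zeta$.
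 \item The last $d$ matrices add the parent conditions again, which leaves the event unchanged. Each has error at most $K_2^{\dep(j)-1}\zeta$.
\end{itemize}
All these matrices have norm at most $1$ by Fact~\ref{fact:psd}, so the errors add. The term thus maps $\Pi\psi_E$ to within $(2d+1)K_2^{\dep(j)-1}\zeta$ of $\Pi\psi_{E_x\wedge(X_j=a)}$. Sum over $x$, using \eqref{eq:psi} and $d\le D^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:network}]
The algorithm outputs $\langle\psi_\varnothing,P_{i_0}^a\psi_\varnothing\rangle$. By \eqref{eq:psi} and Proposition~\ref{prop:error}, applied to the cluster $\{i_0\}$, this is within $K_2^{DT}\zeta$ of $\Pr[X_{i_0}=a]$. Some $k=O(T+\log(1/\xi))$ makes the error at most $\xi/2$. The matrices then have dimension $(2^T/\xi)^{O(1)}$.

It remains to account for finite precision. Suppose that all matrices on the right of \eqref{eq:recursion} are known to within $\epsilon\le1/(2D^2+1)$ in operator norm. Since the exact matrices are contractions, the left side is then known to within $\e K_2\epsilon$. There are at most $DT$ levels. So it suffices to compute the entries of $\Pi Q_j^{a,x}\Pi$, and to round intermediate results, to an accuracy that is inverse polynomial in $2^T/\xi$.

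Each such entry is zero or an integral in at most $qD$ variables. The integrand is a bounded Lipschitz entry of $R^\top\proj aR$, multiplied by two Hermite functions in each variable. Here the $l$th Hermite function is $\mathrm{He}_l$ times the square root of the Gaussian density. It is bounded by $1$ and is $O(\sqrt{l+1})$-Lipschitz, and its squared mass outside $[-b,b]$ is at most $(2l+1)/b^2$. Since $l\le2^{K_1k}$, a Riemann sum with $(2^T/\xi)^{O(1)}$ points gives the required accuracy.
\end{proof}

\section{Spin Systems under the Spectral Condition}\label{sec:spin}
Let $(H,h)$ be as in Theorem~\ref{thm:multi}, and assume without loss of generality that $\delta$ is rational. Implicit constants in this section depend only on $q,\Delta$ and $\delta$.

\subsection{The sampler}
Since $\|s(\sigma)\|^2=n$, adding a multiple of the identity to $H$ does not change $\mu$. We approximate $\lambda_{\min}(H)$ in polynomial time and shift $H$ by a rational multiple of the identity. This gives a matrix $H_+$ with spectrum in $[\delta/4,\Lambda_q-\delta/2]$.

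For integers $r,m\ge1$, define
\begin{equation}\label{eq:sqrt}
 B=2\sum_{l=0}^r\binom{1/2}{l}\Bigl(\frac{H_+}4-I\Bigr)^l,\qquad H'=H_+-B^2,\qquad\gamma^2=8\Bigl(1-\frac\delta{16}\Bigr)^r .
\end{equation}
Thus $B$ is a symmetric approximation to the square root of $H_+$. The block $B_{uv}$ vanishes if $u$ and $v$ are more than $r$ apart in $G$, and $H'_{uv}$ vanishes if they are more than $2r$ apart. Color $V$ greedily with $\chi=(\Delta+1)^{2r}$ colors, so that distinct vertices within distance $2r$ get different colors.

Extend $\mu$ to a distribution $\widehat\mu$ on tuples $(\sigma,z^{(1)},\dots,z^{(m)})$ as follows. Given $\sigma\sim\mu$, the $z^{(l)}$ are independent Gaussian vectors with mean $Bs(\sigma)/\sqrt m$ and identity covariance. Completing the square shows that the conditional law of $\sigma$ is proportional to
\begin{equation}\label{eq:conditional}
 \exp\Bigl(\tfrac12s(\sigma)^\top H's(\sigma)+\Bigl(h+\frac B{\sqrt m}\sum_lz^{(l)}\Bigr)^{\!\top}s(\sigma)\Bigr).
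\end{equation}
Let $h'_v\in\R^q$ have entries $h_{v}(a)+\frac12H'_{vv}(a,a)$.

The sampler starts from a state $(\sigma^0,z^{1-m},\dots,z^0)$. Round $t\ge1$ has two steps, in which $g^t$ and $\tilde g_v^t$ are fresh standard Gaussian vectors.
\begin{enumerate}
 \item Discard $z^{t-m}$ and set $z^t=g^t+Bs(\sigma^{t-1})/\sqrt m$.
 \item Visit the vertices in increasing order of color. At $v$, let $\sigma_u$ denote the most recent spin of each $u\ne v$, and set
 \begin{align*}
  \tilde z_v^t&=\tilde g_v^t+\gamma\,e_{\sigma_v^{t-1}}+\gamma^{-1}\sum_{u\ne v}H'_{vu}e_{\sigma_u},\\
  \sigma_v^t&\sim\pi\Bigl(h'_v+\frac1{\sqrt m}\sum_{l=0}^{m-1}(Bz^{t-l})_v+\gamma\tilde z_v^t\Bigr).
 \end{align*}
\end{enumerate}

\begin{fact}\label{fact:stationary}
Each round preserves $\widehat\mu$.
\end{fact}
\begin{proof}
Step (1) resamples one Gaussian vector from its conditional law. In step (2), let $\pi(y)$ be the law of $\sigma_v$ under \eqref{eq:conditional}, given the other spins. The new spin is drawn from $\pi(y+\gamma z')$, where $z'=\tilde g_v^t+\gamma e_{\sigma_v^{t-1}}$. Since all $e_a$ have the same length, this is the posterior law of a spin with prior $\pi(y)$ given the observation $z'$. Hence the update preserves $\pi(y)$.
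\end{proof}

For a fixed starting state, rounds $1,\dots,T$ form a channel network. Its cells of time $t$ are the spins $\sigma_v^t$ and the channels $z_v^t$ and $\tilde z_v^t$. The starting state contributes only deterministic terms, and we move them into the fields of the spins of time at most $m$. The \emph{blank network} is the one in which these terms are omitted.

\begin{lemma}[Parameter choice]\label{lem:parameters}
There are $r,m,D$ and $\kappa<1$, depending only on $q,\Delta$ and $\delta$, such that this network is $D$-local and $\kappa$-contracting for every $T$.
\end{lemma}

The proof is in Appendix~\ref{app:parameters}. We fix these parameters from now on.

\begin{lemma}\label{lem:mixing}
In the blank network, $\bigl|\Pr[\sigma_v^T=a]-\mu(\sigma_v=a)\bigr|\le O(n)\,\e^{-\Omega(T)}$ for all $v$ and $a$.
\end{lemma}
\begin{proof}
Draw the starting state from $\widehat\mu$. Then $\sigma^T\sim\mu$ by Fact~\ref{fact:stationary}. Given the starting state, the network differs from the blank one by a change $d_j$ in the field of each spin $j$ of time at most $m$. Each $d_j$ is a linear combination, with bounded coefficients, of boundedly many vectors $e_{\sigma_u^0}$ and standard Gaussian vectors. Hence $\E\sum_j\|d_j\|=O(n)$.

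Only the ancestors of $\sigma_v^T$ matter. Those of time at most $m$ are at distance at least $(T-m)/D$ from it. Corollary~\ref{cor:decay} holds for all fields, so we can integrate it along the segment between the two field vectors. The difference of the probabilities is at most $\e^{(K_0-\theta_0(T-m)/D)/2}\,\E\sum_j\|d_j\|$.
\end{proof}

\subsection{Approximation scheme to the partition function}
\begin{proof}[Proof of Theorem~\ref{thm:multi}]
Put $\xi=\varepsilon/(8qn)$. By Lemma~\ref{lem:mixing}, some $T=O(\log(n/\xi))$ brings the marginals of the blank network within $\xi/2$ of those of $\mu$. By Theorem~\ref{thm:network}, we can therefore compute any marginal $\mu(\sigma_v=a)$ to additive error $\xi$ in $(|\Phi|/\varepsilon)^{O(1)}$ bit operations.

Conditioning on some spins replaces $H$ by a principal submatrix and adds entries of $H$ to the field. This increases neither the degree nor the spectral diameter. So conditional marginals can be computed in the same way.

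List the vertices as $v_1,\dots,v_n$. At step $j$, estimate the law of the spin at $v_j$ given the earlier choices. Let $\sigma_{v_j}$ be a value with the largest estimate $\widehat p_j$, and let $p_j$ be its true conditional probability. Then $\widehat p_j$ and $p_j$ are both at least $1/q-2\xi\ge1/(2q)$. Hence $|\ln\widehat p_j-\ln p_j|\le2q\xi=\varepsilon/(4n)$. Since $\mu(\sigma)=\prod_jp_j$,
\[
 \ln Z(H,h)=\tfrac12s(\sigma)^\top Hs(\sigma)+h^\top s(\sigma)-\sum_{j=1}^n\ln p_j .
\]
Replace $p_j$ by $\widehat p_j$ and evaluate each logarithm to accuracy $\varepsilon/(4n)$. The total error is at most $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ising}]
Subtract $J_{11}I$ from $J$, which changes $\ln Z_{\mathrm{Ising}}$ by a known amount. Now $\lambda_{\min}(J)\le0\le\lambda_{\max}(J)$. The Ising model is then the system \eqref{eq:model} with $q=2$, fields $(h_v,-h_v)$, and
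\[
 H=J\otimes\begin{pmatrix}1&-1\\-1&1\end{pmatrix}.
\]
The spectrum of $H$ consists of $0$ and twice the spectrum of $J$. Thus $\sd(H)=2\sd(J)\le\Lambda_2-2\delta$, and Theorem~\ref{thm:multi} applies.
\end{proof}

\appendix

\section{Proof of Contractions}\label{app:contraction}

\subsection{Dependence on a local field}
We prove Lemma~\ref{lem:gate}. Write $p=\pi(y)$, $\ket p=\sum_a\sqrt{p_a}\ket a$, $\bar f=\sum_ap_af_a$ and $d_a=f_a-\bar f$.

For $q=2$, let $R(y)$ have columns $\ket p$, $\sqrt{p_2}\ket1-\sqrt{p_1}\ket2$ and $\ket0$, in this order. Then
\[
 \Theta=\ket0\otimes\bar f+\sqrt{p_1p_2}\,\ket1\otimes(f_1-f_2),
\]
and
\[
 \frac{\partial\Theta}{\partial y_1}=-\frac{\partial\Theta}{\partial y_2}
 =\sqrt{p_1p_2}\Bigl(\sqrt{p_1p_2}\,\ket0+\frac{p_2-p_1}2\ket1\Bigr)\otimes(f_1-f_2).
\]
The vector in the large parentheses has squared length $1/4$. Hence $\|\nabla_y\Theta\|^2=\frac12\Var_p(f)$, and $\frac12=2\Lambda_2^{-2}$.

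For $q\ge3$, let $R(y)=I-(\ket p-\ket0)(\ket p-\ket0)^\top$. This is the reflection that exchanges $\ket0$ and $\ket p$. Then $\Theta=\ket0\otimes\bar f+\sum_a\sqrt{p_a}\ket a\otimes d_a$. By \eqref{eq:softmax},
\[
 \frac{\partial\Theta}{\partial y_b}=\ket0\otimes p_bd_b+\sum_a\sqrt{p_a}\,\ket a\otimes\Bigl(\tfrac12(\one_{a=b}-p_b)d_a-p_bd_b\Bigr).
\]
Since $\sum_ap_a(\one_{a=b}-p_b)d_a=p_bd_b$, the squared norm of this vector is
\[
 p_b^2\|d_b\|^2+\tfrac14\sum_ap_a(\one_{a=b}-p_b)^2\|d_a\|^2 .
\]
Summing over $b$ gives
\[
 \|\nabla_y\Theta\|^2=\frac12\sum_ap_a^2\|d_a\|^2+\frac{1+\|p\|^2}4\Var_p(f).
\]
Let $\Gamma=\operatorname{diag}(p)-pp^\top$, which is positive semidefinite. Then $\sum_ap_a^2\|d_a\|^2=\|\Gamma f\|^2\le\|\Gamma\|\Var_p(f)$. The absolute row sums of $\Gamma$ are $2p_a(1-p_a)\le\frac12$, and its trace is $1-\|p\|^2$. So the coefficient of $\Var_p(f)$ is at most
\[
 \frac12\min\Bigl\{\frac12,1-\|p\|^2\Bigr\}+\frac{1+\|p\|^2}4\le\frac58=2\Lambda_q^{-2}.
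\]

\subsection{Dependence on a spin}
We prove Lemma~\ref{lem:channel}. Write $A^\top\nabla f=(w_1,\dots,w_q)$, and let $\phi_a$ be the density of $g+Ae_a$. For $\lambda\in[0,1]$ and $a\ne b$, the density of $g+A((1-\lambda)e_a+\lambda e_b)$ equals
\[
 \phi_a^{1-\lambda}\phi_b^\lambda\exp\Bigl(\tfrac12\lambda(1-\lambda)\|A(e_a-e_b)\|^2\Bigr)\le\e^{\alpha^2/4}\phi_a^{1-\lambda}\phi_b^\lambda .
\]
The function $\lambda\mapsto\phi_a^{1-\lambda}\phi_b^\lambda$ is convex. The trapezoid rule with nodes $0,\frac12,1$ therefore bounds its integral by $\frac14(\sqrt{\phi_a}+\sqrt{\phi_b})^2$. Integrating the derivative of $f$ along the segment and applying Cauchy--Schwarz, we get
\[
 \E\|f(g+Ae_a)-f(g+Ae_b)\|^2\le\frac{\e^{\alpha^2/4}}4\int\|w_a-w_b\|^2\bigl(\sqrt{\phi_a}+\sqrt{\phi_b}\bigr)^2 .
\]
Multiply by $p_ap_b$, sum over $a<b$, and use $\|w_a-w_b\|^2\le2\|w_a\|^2+2\|w_b\|^2$. The left side of the lemma is then at most
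\[
 \frac{\e^{\alpha^2/4}}2\int\sum_a\|w_a\|^2\;p_a\sum_{b\ne a}p_b\bigl(\sqrt{\phi_a}+\sqrt{\phi_b}\bigr)^2 .
\]
By Cauchy--Schwarz again, $(\sqrt{\phi_a}+\sqrt{\phi_b})^2\le\phi_a/(1-p_a)+\phi_b/p_a$. So the factor multiplying $\|w_a\|^2$ is at most $\sum_{b\in[q]}p_b\phi_b$. This proves the lemma.

\section{Parameter Choices for the Sampler}\label{app:parameters}
\begin{proof}[Proof of Lemma~\ref{lem:parameters}]
\emph{The residual.} The spectrum of $H_+$ lies in $[\delta/4,2]$, so $0\preceq I-H_+/4\preceq(1-\delta/16)I$. In the series $\sqrt{1-x}=1-\sum_{l\ge1}c_lx^l$, the coefficients $c_l$ are positive and sum to $1$. Hence $\sqrt{H_+}\preceq B\preceq2I$ and $\|B-\sqrt{H_+}\|\le2(1-\delta/16)^r$. These matrices commute, so
\[
 \|B\|\le2,\qquad\|H'\|\le\gamma^2 .
\]

\emph{Locality.} Arcs join cells whose vertices are within distance $2r$ in $G$, and they increase the time by at most $m$. All arc matrices have norm at most $\max\{2,\gamma\}$. Along a directed path within one round, the colors of the spins strictly increase, so such a path has at most $2\chi+1$ cells. The network is therefore $D$-local for some $D$ depending only on $\Delta,\delta,r$ and $m$.

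\emph{Columns of $A$.} The spin $\sigma_u^t$ enters $z^{t+1}$ through the block column $B_{\cdot u}/\sqrt m$, and it enters $\tilde z_u^{t+1}$ through $\gamma I$. For each $v\ne u$ it enters at most one of $\tilde z_v^t$ and $\tilde z_v^{t+1}$, through $H'_{vu}/\gamma$. So we may take
\[
 \alpha^2=4/m+2\gamma^2 .
\]

\emph{Blocks of $W$.} Let $H'_<$ keep the blocks $H'_{vu}$ in which $u$ has a smaller color than $v$. Reading off the two steps of the sampler,
\[
 W^{t,t}=H'_<,\qquad W^{t+1,t}=\frac{B^2}m+\gamma^2I+(H'_<)^\top,\qquad W^{t+s,t}=\frac{B^2}m\quad(2\le s\le m),
\]
and the other blocks vanish.

We bound $\|H'_<\|$ by the usual dyadic decomposition of a triangular matrix. Number the colors from $0$, and group the pairs of colors by the most significant binary digit in which they differ. Each of the $\lceil\log_2\chi\rceil$ groups consists of submatrices of $H'$ with disjoint rows and disjoint columns. So each group has norm at most $\|H'\|$, and $\|H'_<\|\le\lceil\log_2\chi\rceil\gamma^2$. Since $\|B^2\|\le\Lambda_q-\delta/2+\gamma^2$, we may choose the $\beta_s$ with
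\[
 \sum_s\beta_s\le\Lambda_q-\frac\delta2+2\bigl(1+\lceil\log_2\chi\rceil\bigr)\gamma^2 .
\]

\emph{Conclusion.} The quantity $\log_2\chi$ is linear in $r$, while $\gamma^2$ decays exponentially in $r$. As $r,m\to\infty$, we have $\alpha\to0$, and the bound on $\e^{\alpha^2/4}\Lambda_q^{-2}(\sum_s\beta_s)^2$ tends to $(1-\delta/(2\Lambda_q))^2<1$. Fix $r$ and $m$ so large that $\alpha\le1$ and this bound is below $1$, and let $\kappa$ be its value.
\end{proof}

\end{document}
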